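\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\Hi}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title[Conformal hypercontractivity]
{Optimal hypercontractivity on the local algebras of conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lee and Ricard showed that the Ornstein-Uhlenbeck semigroup of a
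$q$-Araki-Woods algebra loses hypercontractivity when the modular generator is
unbounded, which is the situation met in quantum field theory. We prove that
the conformal Hamiltonian does generate a hypercontractive semigroup, on the
type III$_1$ local algebras of every chiral conformal field theory, free or
not. The optimal time is the same for all theories: $e^{-tL_0}$ is a
contraction from $L^p$ to $L^r$ exactly when
$e^{-t}\le\tan(\pi/2r)/\tan(\pi/2p)$. This is the bilinear case of a
Brascamp-Lieb inequality for the vacuum on any number of disjoint intervals,
for which we find all admissible exponents.
\end{abstract}

\maketitle

\section{Introduction}

Hypercontractivity began as a property of the Hamiltonian of a free quantum
field. In its sharp form, for the Ornstein-Uhlenbeck semigroup $O_t$, it reads
as follows \cite{Ne}.

\begin{thm}[Nelson, 1973]
If $1<p\le r<\infty$, then $O_t$ is a contraction from $L^p$ to $L^r$ exactly
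when $e^{-2t}\le (p-1)/(r-1)$.
\end{thm}

The same condition governs fermions \cite{CL} and $q$-gaussians \cite{Bi}.
Those algebras are tracial, whereas the local algebras of a relativistic field
are of type III. Lee and Ricard \cite{LR} took up the type III problem on the
$q$-Araki-Woods algebras, $-1\le q<1$, whose modular group is induced by a
one-particle operator $A$. They found a dichotomy.

\begin{thm}[Lee and Ricard, 2011]
Let $1<p<2$. The $q$-Ornstein-Uhlenbeck semigroup becomes a contraction from
$L^p$ to $L^2$ in finite time if and only if $A$ is bounded.
\end{thm}

Sharp logarithmic Sobolev inequalities for these semigroups have since been
obtained by Wu \cite{Wu}, and bosonic Gaussian semigroups with finitely many
modes are treated in \cite{LWW}. These results depend on a Gaussian structure.
Moreover, the local algebras of a free field always have an unbounded $A$.

We show that Nelson's theorem has an exact counterpart on local algebras, with
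no Gaussian structure at all, once the number operator is replaced by the
conformal Hamiltonian. Let $\A$ be a local M\"obius covariant net on the circle
$\R\cup\{\infty\}$, with vacuum state $\omega$. Examples are the $U(1)$-current
net, whose algebras are bosonic Araki-Woods factors, and the Virasoro, loop
group, lattice and moonshine nets. We exclude the trivial net $\A(I)=\C$. The
dilation $s\mapsto e^{-t}s$ induces an endomorphism $T_t$ of $\A(-1,1)$, whose
extension to $L^2$ is $e^{-tL_0}$. We use the symmetric $L^p$ norms
$\norm{\cdot}_{p,I}$ of $(\A(I),\omega)$.

\begin{thm}\label{thm-hyper}
For $1<p\le r<\infty$ and $t\ge0$,
$$\norm{T_t}_{L^p\to L^r}\le1\quad\text{if and only if}\quad
e^{-t}\le\frac{\tan(\pi/2r)}{\tan(\pi/2p)}.$$
For smaller $t$, the map $T_t$ is not bounded from $L^p$ to $L^r$.
\end{thm}

We deduce this from a multilinear inequality. View the circle as the boundary
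of the hyperbolic plane. For disjoint intervals $I,J$, let $d(I,J)\ge0$ be the
distance between the geodesic joining the endpoints of $I$ and the one joining
the endpoints of $J$.

\begin{thm}\label{thm-BL}
Let $I_1,\dots,I_n$ be pairwise disjoint intervals and $1<p_j<\infty$. Then
\begin{equation}\label{eq-BL}
|\omega(x_1\cdots x_n)|\le\prod_{j=1}^n\norm{x_j}_{p_j,I_j}
\qquad\text{for all }x_j\in\A(I_j)
\end{equation}
if and only if
\begin{equation}\label{eq-cond}
\tan\frac{\pi}{2p_i}\,\tan\frac{\pi}{2p_j}\le e^{d(I_i,I_j)}
\qquad\text{for all }i\ne j.
\end{equation}
If \eqref{eq-cond} fails, then \eqref{eq-BL} fails with any constant.
\end{thm}

Only pairs of intervals enter the condition. For instance, $p_j=2$ is allowed
for every partition of the circle, however large $n$ is. A limiting case
concerns the relative entropy $S_\psi(I)=S(\psi|_{\A(I)}\Vert\omega|_{\A(I)})$.
We write $I'$ for the interior of the complement of $I$.

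\begin{cor}\label{cor-ent}
If $I_1,\dots,I_n$ are pairwise disjoint subintervals of $I$, then every normal
state $\psi$ on $\A(I)$ satisfies
$$\sum_j e^{d(I_j,I')}S_\psi(I_j)\le S_\psi(I).$$
In particular, $R\mapsto S_\psi(-R,R)/R$ is nondecreasing.
\end{cor}

The method also bounds Euclidean correlation functions. Let $\Om$ be the vacuum
vector and $P$ the generator of translations.

\begin{thm}\label{thm-discs}
Consider pairwise disjoint open discs in $\C$ with centers $s_j+it_j$ and radii
$r_j$, where $t_1\ge\dots\ge t_n$. Put $I_j=(s_j-r_j,s_j+r_j)$. For all
$x_j\in\A(I_j)$,
$$\big|\la\Om,x_1e^{-(t_1-t_2)P}x_2\cdots e^{-(t_{n-1}-t_n)P}x_n\Om\ra\big|
\le\prod_{j=1}^n\norm{x_j}_{2,I_j}.$$
\end{thm}

Thus the amplitude of a sphere with $n$ round holes, which may touch, is an
$n$-linear form of norm one on the vacuum Hilbert space. Bounded genus zero
amplitudes for diffeomorphism covariant nets were constructed by Henriques and
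Tener \cite{HT}. For unitary vertex operator algebras, the norm one bound for
the bilinear insertion map, which corresponds to $n=3$, appears in \cite{SL}.
Earlier $L^p$ estimates for inclusions of intervals concern nuclearity for
$p\in\{1,2,\infty\}$ under a trace class condition on $e^{-tL_0}$ \cite{BDL}.
We assume neither such a condition nor a stress tensor.

As in Gross's method \cite{Gr}, we differentiate along a path of exponents, and
as in the heat flow proofs of the Brascamp-Lieb inequality \cite{CLL,BCCT}, we
let the densities evolve. An element of $L^p$ is pictured as a circular cap of
angle $\pi/p$. Condition \eqref{eq-cond} says that the caps are disjoint, and
we find a quantity that is monotone as a horizontal line sweeps across them.
There is no tensor product on which to run an induction. Its substitute is the
cocycle flow that Ceyhan and Faulkner \cite{CF} used to prove a conjecture of
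Wall \cite{Wa}; their energy formula is the essential outside input. The
entropy-energy estimate that we draw from it is of the kind proved by Longo
\cite{Lo} for localized states. Locality is needed, so the non-local
$q$-deformed algebras of \cite{LR} are not covered.

Section \ref{sec-nets} fixes the setting. Section \ref{sec-cut} shows how local
lower bounds for the energy can be added. Section \ref{sec-sweep} contains the
main differential inequality, and Section \ref{sec-approx} derives from it the
inequalities stated above. The converse statements are proved in Section
\ref{sec-converse}.

\section{Conformal nets and the conformal semigroup}\label{sec-nets}

Intervals are open, connected, nonempty and not dense. Inner products are
linear on the right. A \emph{local M\"obius covariant net} is an increasing
family of von Neumann algebras $\A(I)\subset B(\Hi)$ that commute for disjoint
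intervals. It comes with a strongly continuous positive energy unitary
representation $U$ of $PSL_2(\R)$ such that
$U(\gamma)\A(I)U(\gamma)^*=\A(\gamma I)$. The invariant vectors are the
multiples of a unit vector $\Om$, which is cyclic for the net. We put
$\omega=\la\Om,\cdot\,\Om\ra$ and $\gamma\cdot x=U(\gamma)xU(\gamma)^*$.

For a real polynomial $f$ of degree at most 2, define $H(f)$ by
$e^{i\eps H(f)}=U(\exp(\eps f\partial_s))$. It is positive when $f\ge0$. We
have $P=H(1)$ and $L_0=H((1+s^2)/2)$. For $X=H(f)$ we write
$\alpha^X_\eps(x)=e^{i\eps X}xe^{-i\eps X}$.

The following facts are standard \cite{GF,GL}. The vector $\Om$ is cyclic and
separating for $\A(I)$, and $\A(I)'=\A(I')$. The modular operators
$\Delta_I=e^{-K_I}$ are given by
$$K_{(a,b)}=2\pi H\Big(\frac{(s-a)(b-s)}{b-a}\Big),\qquad
K_{(a,\infty)}=2\pi H(s-a),\qquad K_{I'}=-K_I.$$
As $|s|\to\infty$, $\Delta_I^{is}$ tends weakly to the projection onto
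$\C\Om$. We write $\sigma_s$ for the modular group.

For $I=(a,b)$ of length $\ell$, put $X_a=H((b-s)^2/\ell^2)$ and
$X_b=H((s-a)^2/\ell^2)$. For $\eps\ge0$, both $\alpha^{X_a}_\eps$ and
$\alpha^{X_b}_{-\eps}$ map $\A(I)$ into itself, and
\begin{equation}\label{eq-scale}
\Delta_I^{is}X_a\Delta_I^{-is}=e^{-2\pi s}X_a,\qquad
\Delta_I^{is}X_b\Delta_I^{-is}=e^{2\pi s}X_b.
\end{equation}
Comparing polynomials gives
\begin{equation}\label{eq-poly}
P=X_a+X_b+\frac{K_I}{\pi\ell},\quad
K_{(a,\infty)}=K_I+2\pi\ell X_b,\quad K_{(-\infty,b)}=K_I+2\pi\ell X_a.
\end{equation}

Let $D$ be the density of $\omega$ in Haagerup's space $L^1(\A(I))$, see
\cite{PX}. We set
$$\norm{x}_{p,I}=\norm{D^{\frac1{2p}}xD^{\frac1{2p}}}_p.$$
These norms are M\"obius covariant. We identify $\Hi$ with $L^2(\A(I))$, so
that $\Om=D^{1/2}$, $\Delta^{is}\xi=D^{is}\xi D^{-is}$, and $\A(I')$ acts by
right multiplication. With $1/p+1/p'=1$, duality gives
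\begin{equation}\label{eq-dual}
\norm{x}_{p,I}=\sup\{|\omega(xy)|:y\in\A(I'),\ \norm y_{p',I'}\le1\}.
\end{equation}
For $I=(-1,1)$ the semigroup is $T_t=\alpha_{-t}^{H(s)}$, and the
Schroer-Wiesbrock formula \cite[Theorem 2.1]{BDL} reads
\begin{equation}\label{eq-SW}
\Delta^{1/4}T_t(x)\Om=e^{-tL_0}\Delta^{1/4}x\Om.
\end{equation}

We also need some properties of relative entropy \cite[Chapters 5 and 12]{OP}.
On states of a $C^*$-algebra it is jointly weak$^*$ lower semicontinuous, and
it does not increase under composition with a unital $*$-homomorphism. Relative
to a product state, it is at least the sum of the relative entropies of the two
marginals. For bounded self-adjoint $V$ in a von Neumann algebra, Araki's
perturbed functional $\omega^V$ satisfies
\begin{equation}\label{eq-gibbs}
\log\omega^V(1)=\max_\psi\big[\psi(V)-S(\psi\Vert\omega)\big],\qquad
S(\psi\Vert\omega)=\sup_{\omega^V(1)=1}\psi(V).
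\end{equation}
Here $\psi$ denotes a normal state, and the maximum is attained at
$\omega^V/\omega^V(1)$. If $V_n\to V$ boundedly and strongly, then
$\omega^{V_n}\to\omega^V$ in norm.

\section{Local lower bounds for the energy}\label{sec-cut}

\subsection{Forms on finite energy vectors}

Let $\Q$ be the domain of $L_0^{1/2}$ with its graph norm. The group acts
strongly continuously on $\Q$. Each $X=H(f)$ satisfies
$\norm{X\xi}\le C\norm{(1+L_0)\xi}$, hence $|X|\le C(1+L_0)$. So $X$ defines a
continuous Hermitian form $X(\eta,\xi)$ on $\Q$, which is linear in $f$. From
now on \emph{form} means continuous Hermitian form on $\Q$. We abbreviate
$h(\xi,\xi)$ to $h(\xi)$, and regard bounded self-adjoint operators as forms.

For a self-adjoint $X$ and $\eta,\xi$ in the domain of $|X|^{1/2}$, the
spectral theorem gives
\begin{equation}\label{eq-taylor}
\norm{(e^{i\eps X}-1)\xi}^2=o(|\eps|),\qquad
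\la\eta,(e^{i\eps X}-1)\xi\ra=i\eps X(\eta,\xi)+o(|\eps|).
\end{equation}
If $X\ge0$, this also holds for complex $\eps$ with $\im\eps\ge0$. Moreover,
\begin{equation}\label{eq-besov}
\xi\in\operatorname{Dom}|X|^{1/2}\iff
\int_0^1\norm{(e^{i\eps X}-1)\xi}^2\,\frac{d\eps}{\eps^2}<\infty.
\end{equation}
For $I=(-1,1)$, a small rotation is a product of three shears from the groups
generated by $X_a$ and $X_b$, with parameters depending smoothly on the angle
and comparable to it. By \eqref{eq-besov} and covariance,
$\Q=\operatorname{Dom}X_a^{1/2}\cap\operatorname{Dom}X_b^{1/2}$ for all
$(a,b)$.

Let $\B$ be the set of $x\in B(\Hi)$ with
$\norm{\gamma\cdot x-x}=O(\operatorname{dist}(\gamma,1)^{3/4})$. It is a
M\"obius invariant $*$-algebra, closed under inverses and under square roots of
positive invertible elements. By \eqref{eq-besov} its elements act boundedly on
$\Q$. For $x\in\B$ and $X=H(f)$, \eqref{eq-taylor} gives
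$$\delta_Xx(\eta,\xi):=\frac d{d\eps}\Big|_0\la\eta,\alpha^X_\eps(x)\xi\ra
=i\big[X(\eta,x\xi)-X(x^*\eta,\xi)\big].$$
For $g\in\B$ and $G=g^*g$ define the forms
\begin{align}
\{X,G\}(w)&=2\re X(Gw,w),\notag\\
\Lambda^X_g(w)&=X(gw)-\tfrac12\{X,G\}(w)=\im\delta_Xg(gw,w).\label{eq-Lambda}
\end{align}

A form is \emph{localized in $I$} if it is a pointwise limit on $\Q$ of
self-adjoint elements of $\A(I)$. Its value at $\xi$ then depends only on the
functional that $\xi$ induces on $\A(I)$. If $h$ is localized in $I$ and
$g\in\B\cap\A(I)$, so is $h(g\,\cdot)$. When $I=(a,b)$, the forms $\Lambda_g^X$
and $\delta_X(g^*g)$ are localized in $I$ as well. Indeed, for $X=X_a,X_b,K_I$
one can use one-sided difference quotients, and these three span all the
$H(f)$.

Finally, let $g=g_1\cdots g_n$, where the $g_j\in\B$ belong to the algebras of
intervals with disjoint closures. Then
$\alpha^X_\eps(g)-g=\sum_j(\alpha^X_\eps(g_j)-g_j)\prod_{k\ne j}g_k
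+O(|\eps|^{3/2})$, so
\begin{equation}\label{eq-leibniz}
\Lambda^X_g(w)=\sum_j\Lambda^X_{g_j}(w_j),\qquad w_j=\prod_{k\ne j}g_k\,w.
\end{equation}

\subsection{Cutting a vector}

The aim of this section is the following statement.

\begin{prop}\label{prop-glue}
\begin{enumerate}
\item If $h_1,\dots,h_n$ are localized in pairwise disjoint intervals of $\R$
and $h_j\le P$ for each $j$, then $\sum_jh_j\le P$.
\item Let $I=(a,b)$ have length $\ell$, and let $h_a\le X_a$ and $h_b\le X_b$
be localized in $I$. If $V=V^*\in\A(I)$ and $\omega^V(1)=1$, then
$h_a+h_b+V/(\pi\ell)\le P$.
\end{enumerate}
\end{prop}

Fix an interval $I$ and a unit vector $\xi\in\Q\subset L^2(\A(I))$. Put
$\psi=\xi\xi^*$ and $\psi'=\xi^*\xi$, with powers taken on their supports. Let
$u_s=D^{is}\psi^{-is}\in\A(I)$, and let $u'_s\in\A(I')$ be right multiplication
by $\psi'^{is}D^{-is}$. Since $\psi^{is}\xi=\xi\psi'^{is}$, we have
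$\Delta^{is}\xi=u_su'_s\xi$. Set
$$\xi_s=u_s\xi,\qquad\xi'_s=u'_s\xi.$$
The vector $\xi_s$ induces the same state as $\xi$ on $\A(I')$, and the same
state as $\Delta^{is}\xi$ on $\A(I)$. For $\xi'_s$ the two algebras are
exchanged. Also $\xi_s=\Delta^{is}\xi'_{-s}$.

The next identity is well known (compare \cite{CF,Lo}). We include a proof for
the sake of the domains.

\begin{lem}\label{lem-pure}
$S_\xi(I)=S_\xi(I')+K_I(\xi)$, the value $+\infty$ being allowed.
\end{lem}
\begin{proof}
We have $u_s\xi=D^{is}\xi\psi'^{-is}=e^{-isZ}\xi$ and
$u'_s\xi=\psi^{is}\xi D^{-is}=e^{isZ'}\xi$, where $e^{-Z}$ and $e^{-Z'}$ are
relative modular operators. By Araki's definition, $S_\xi(I)$ and $S_\xi(I')$
are the expectations of $Z$ and $Z'$ in $\xi$. The negative parts have finite
expectation, because $e^{-Z}$ and $e^{-Z'}$ have expectation at most 1. Now
$$\norm{(1-u_s)\xi}\le\norm{(1-\Delta^{is})\xi}+\norm{(1-u'_s)\xi},$$
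and symmetrically. By \eqref{eq-besov}, if one entropy is finite then so is the
other. In that case take the expectation in $\xi$ of
$$1-u_su'_s=(1-u_s)+(1-u'_s)-(1-u_s)(1-u'_s).$$
Since $\norm{(1-u_s^*)\xi}^2\le2\re\la\xi,(1-u_s)\xi\ra$, the last term
contributes $o(s)$ by \eqref{eq-taylor}. The terms of order $s$ give the
result.
\end{proof}

\begin{lem}\label{lem-cut}
Let $I=(a,b)$ and $X\in\{X_a,X_b\}$, or let $I=(c,\infty)$ and $X=P$. Then
$\xi_s,\xi'_s\in\Q$ and
$$X(\xi_s)+X(\xi'_s)=X(\xi)+X(\Delta^{is}\xi).$$
\end{lem}
\begin{proof}
We use \cite[Lemma 2]{CF}. In our notation it states the following. If $X\ge0$
generates the translations of a half-sided modular inclusion into $\A(I)$, with
$\Delta^{is}X\Delta^{-is}=e^{-2\pi s}X$, then for every vector state $\xi$ with
$X(\xi)<\infty$ there is $R\in[0,X(\xi)]$ such that
$$X(\xi'_s)=R+e^{2\pi s}(X(\xi)-R)\qquad(s\in\R).$$
This applies to $X_a$. From $\xi_s=\Delta^{is}\xi'_{-s}$ we get
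$X_a(\xi_s)=e^{2\pi s}R+X_a(\xi)-R$, and the identity follows. For $X_b$,
exchange $I$ and $I'$. Both energies being finite, the vectors lie in $\Q$. The
half-line is handled by covariance.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-glue}]
(1) By induction it is enough to treat $h_1$ localized in $(-\infty,c)$ and
$h_2$ localized in $I=(c,\infty)$. Then
$$h_1(\xi)+h_2(\xi)=h_1(\xi_s)+h_2(\xi'_s)\le P(\xi_s)+P(\xi'_s)
=(1+e^{2\pi s})P(\xi).$$
Let $s\to-\infty$.

(2) The space $\A(I)\Om\cap\Q$ is dense in $\Q$. Indeed, if
$\overline J\subset I$, it contains $U(k)\A(J)\Om$ for every test function $k$
supported near the identity. The operator $U(k)$ is bounded from $\Hi$ to $\Q$,
the space $\A(J)\Om$ is dense in $\Hi$, and $U(k)\to1$ strongly on $\Q$ along
an approximate identity. So it suffices to test the inequality on a unit vector
$\xi\in\A(I)\Om\cap\Q$.

On $\A(I')$ the state of $\xi$ is dominated by a multiple of $\omega$. Hence
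$S_\xi$ is finite on $I'$, $(-\infty,a)$ and $(b,\infty)$. By Lemma
\ref{lem-pure} it is finite on their complements too.

Cut $\xi$ at $I$. The vectors $\xi_s$ and $\xi$ have the same entropies on $I$,
$I'$ and $(-\infty,a)$. By Lemma \ref{lem-pure}, $K_I(\xi_s)=K_I(\xi)$. The
same lemma for $(a,\infty)$ and \eqref{eq-poly} then give
$$S_{\xi_s}(a,\infty)=S_\xi(a,\infty)+2\pi\ell\big(X_b(\xi_s)-X_b(\xi)\big).$$
As $X_b(\xi'_s)\ge h_b(\xi'_s)=h_b(\xi)$, Lemma \ref{lem-cut} yields
\begin{equation}\label{eq-upper}
\limsup_{s\to+\infty}S_{\xi_s}(a,\infty)\le S_\xi(a,\infty)-2\pi\ell\,h_b(\xi).
\end{equation}

For a lower bound, consider the $*$-homomorphisms
$$\pi_s:\A(I)\otimes_{\max}\A(b,\infty)\to\A(a,\infty),\qquad
x\otimes y\mapsto\Delta_I^{is}x\Delta_I^{-is}\,y.$$
The states $\omega\circ\pi_s$ tend weak$^*$ to $\omega\otimes\omega$. For every
$s$, the two marginals of $\la\xi_s,\pi_s(\cdot)\xi_s\ra$ are the states of
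$\xi$ on $\A(I)$ and on $\A(b,\infty)$. The same holds for any weak$^*$ cluster
point. Monotonicity, lower semicontinuity and superadditivity give
$$\liminf_{s\to+\infty}S_{\xi_s}(a,\infty)\ge S_\xi(I)+S_\xi(b,\infty).$$
(A cluster point with finite entropy relative to $\omega\otimes\omega$ is
normal on the spatial tensor product, so the choice of $C^*$-norm is harmless.)
Combining this with \eqref{eq-upper}, and arguing in the same way with $X_a$
and $s\to-\infty$, we obtain
\begin{align*}
2\pi\ell\,h_b(\xi)+S_\xi(I)&\le S_\xi(a,\infty)-S_\xi(b,\infty),\\
2\pi\ell\,h_a(\xi)+S_\xi(I)&\le S_\xi(-\infty,b)-S_\xi(-\infty,a).
\end{align*}
By Lemma \ref{lem-pure}, the right-hand sides add up to
$K_{(a,\infty)}(\xi)-K_{(b,\infty)}(\xi)=2\pi\ell P(\xi)$. Finally,
$V(\xi)\le S_\xi(I)$ by \eqref{eq-gibbs}.
\end{proof}

\section{Sweeping a disc}\label{sec-sweep}

\subsection{The weights}

Until the end of the proof of Theorem \ref{thm-main}, $I=(a,b)=(-1,1)$,
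$\M=\A(I)$ and $K=K_I$. Let $\Y$ be the set of positive invertible $y\in\M$
with $\omega(y)=1$. For $y\in\Y$, the density $\rho=D^{1/2}yD^{1/2}$ is
comparable to $D$. Hence the Connes cocycle extends to
$$g_z(y)=\rho^zD^{-z}\in\M,\qquad|\re z|\le\tfrac12.$$
This function and its inverse are bounded and strongly continuous on the strip,
and holomorphic inside (see \cite[Theorem VIII.3.17]{Ta}). For $s\in\R$,
\begin{equation}\label{eq-boundary}
g_{is}\text{ is unitary},\qquad
g_z^*g_z=\sigma_s(y^{\pm1})\ \text{ for }z=\pm\tfrac12+is.
\end{equation}
For $0<\theta<\frac12$ put
$$G_\theta(y)=g_\theta(y)^*g_\theta(y)=D^{-\theta}\rho^{2\theta}D^{-\theta}.$$
It has norm one in $L^p$ for $1/p=2\theta$.

\begin{lem}\label{lem-G}
The map $(\theta,y)\mapsto G_\theta(y)$ is smooth in norm. If $c\le y\le C$,
then $c^{2\theta}\le G_\theta(y)\le C^{2\theta}$, and $G_\theta$ preserves
strong convergence of sequences of such $y$.
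\end{lem}
\begin{proof}
The relative modular operator of $\rho$ and $D$ is $\Delta^{1/2}y\Delta^{1/2}$,
in the sense of closed forms. Thus
$G_\theta(y)=\Delta^{-\theta}(\Delta^{1/2}y\Delta^{1/2})^{2\theta}
\Delta^{-\theta}$, and the bounds follow from operator monotonicity. The
resolvent formula for the power gives, weakly,
\begin{align*}
G_\theta(y)&=\frac{\sin2\pi\theta}\pi\int_0^\infty\Delta^{\frac12-\theta}
(\Delta+\lambda y^{-1})^{-1}\Delta^{\frac12-\theta}\lambda^{2\theta-1}d\lambda\\
&=\frac{\sin2\pi\theta}\pi\,W_\theta^*R(y)W_\theta.
\end{align*}
Here $W_\theta:\Hi\to L^2(\R_+;\Hi)$ and the multiplication operator $R(y)$ are
\begin{align*}
(W_\theta\xi)(\lambda)&=\lambda^{\theta-\frac12}(\Delta+\lambda)^{-\frac12}
\Delta^{\frac12-\theta}\xi,\\
R(y)_\lambda&=\big(\Delta(\Delta+\lambda)^{-1}
+\lambda(\Delta+\lambda)^{-\frac12}y^{-1}(\Delta+\lambda)^{-\frac12}\big)^{-1}.
\end{align*}
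For $0<\re\theta<\frac12$, $W_\theta$ is holomorphic, with
$\norm{W_\theta}^2=\pi/\sin(2\pi\re\theta)$. The operator $R(y)$ is the inverse
of a bounded affine function of $y^{-1}$ which is at least $\min(1,C^{-1})$.
Smoothness follows, and dominated convergence gives the last assertion.
\end{proof}

Call $y$ \emph{smooth} if $\gamma\mapsto\gamma\cdot y$ is smooth in norm. Every
$y\in\Y$ is a strong limit of smooth elements of $\Y$ with the same bounds. To
see this, average $\gamma\cdot y$ against smooth probability densities
supported in $\{\gamma:\gamma\overline I\subset I\}$ and concentrating at the
identity.

\subsection{Main estimate}

Consider positive invertible operators $G(t)\in\B\cap\A(I(t))$, for $t$ in an
open interval, where the $I(t)$ are bounded intervals with continuous
endpoints. We call the family \emph{admissible} if at each $t$:
\begin{itemize}
\item $\norm{G(t+\eps)-G(t)}=O(|\eps|^{3/4})$;
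\item $\dot G(w)=\frac d{dt}\la w,G(t)w\ra$ exists for all $w\in\Q$;
\item $\dot G\le\{P,G\}$.
\end{itemize}
By uniform boundedness $\dot G$ is a form. It is localized in every interval
containing $\overline{I(t)}$.

Take the disc with center $s_0+it_0$ and radius $r$. The horizontal line at
height $t=t_0-r\cos\varphi$ cuts off, below itself, a cap with interior angles
$\varphi\in(0,\pi)$. Its chord lies over $I(t)=m_t(I)$, where
$m_t(s)=s_0+(r\sin\varphi)s$.

\begin{thm}\label{thm-main}
Let $y\in\Y$ be smooth and $0<\varphi_0<\pi$. Then the family
\begin{equation}\label{eq-family}
G(t)=m_t\cdot G_{\varphi/2\pi}(T_\tau y),\qquad
\tau=\log\frac{\tan(\varphi_0/2)}{\tan(\varphi/2)},
\end{equation}
is admissible for $0<\varphi<\varphi_0$.
\end{thm}

Two lemmas precede the proof.

\begin{lem}\label{lem-reg}
If $y\in\Y$ is smooth and $0<\theta<\frac12$, then $g_\theta(y)\in\B$.
\end{lem}
\begin{proof}
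Let $\alpha=\alpha^X_\eps$ with $X\in\{X_a,X_b,K\}$ and $|\eps|\le\frac12$. Put
$\kappa(z)=\alpha(g_z)g_z^{-1}$. It is unitary for $\re z=0$, and
$$\kappa^*\kappa=1+(g_z^{-1})^*\big(\alpha(g_z^*g_z)-g_z^*g_z\big)g_z^{-1}.$$
By \eqref{eq-scale}, \eqref{eq-boundary} and the smoothness of $y^{\pm1}$,
$$\log\norm{\kappa(\pm\tfrac12+is)}\le C\min(1,|\eps|e^{2\pi|s|}).$$
Fix $\theta<\theta'<\frac12$. We apply the Poisson estimate to the matrix
coefficients of $\kappa$, separately in $0<\re z<\frac12$ and in
$-\frac12<\re z<0$. These strips have width $\frac12$. So for $|z|\le\theta'$,
the harmonic measure of the outer line has density at most $Ce^{-2\pi|s|}$.
Therefore
$$\norm{\kappa(z)}\le1+C|\eps|\log(1/|\eps|)\qquad(|z|\le\theta').$$
For a unit vector $\xi$, the function $\la\xi,\kappa(z)\xi\ra-1$ vanishes at
$0$, and its real part is at most $C|\eps|\log(1/|\eps|)$ on this disc. By the
Borel-Carath\'eodory inequality, its modulus at $\theta$ obeys the same bound
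with another constant. The norm is at most twice the numerical radius, so
$\norm{\alpha(g_\theta)-g_\theta}\le C|\eps|\log(1/|\eps|)$. The three
one-parameter groups provide local coordinates on $PSL_2(\R)$, which finishes
the proof.
\end{proof}

For smooth $y\in\Y$, put $G=G_\theta(y)$, $\varphi=2\pi\theta$ and
$$E_a=\frac d{d\eps}\Big|_{0^+}G_\theta(\alpha^{X_a}_\eps y),\qquad
E_b=\frac d{d\eps}\Big|_{0^+}G_\theta(\alpha^{X_b}_{-\eps}y).$$
These belong to $\M$, so the forms
$$A_a=-\frac{E_a+\cos\varphi\ \delta_{X_a}G}{\sin\varphi},\qquad
A_b=-\frac{E_b-\cos\varphi\ \delta_{X_b}G}{\sin\varphi}$$
are localized in $I$. The next lemma is an infinitesimal version of the
monotonicity of relative modular operators under restriction.

\begin{lem}\label{lem-end}
$A_a\le\{X_a,G\}$ and $A_b\le\{X_b,G\}$.
\end{lem}
\begin{proof}
Let $\eps>0$ and $y_\eps=\alpha_\eps^{X_a}y\in\Y$. For $0\le\re z\le\frac12$ we
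have $\im e^{2\pi iz}\ge0$. Hence
$$F(z)=g_z(y)\exp(i\eps e^{2\pi iz}X_a)\,g_z(y_\eps)^{-1}$$
is bounded and strongly continuous on this strip, and holomorphic inside. It is
unitary for $\re z=0$. By \eqref{eq-scale},
$\alpha^{X_a}_{\eps e^{-2\pi s}}(\sigma_s y)=\sigma_s(y_\eps)$. So
\eqref{eq-boundary} shows that $F^*F=1$ at $z=\frac12+is$. Thus
$\norm{F(\theta)}\le1$, that is,
$$\norm{g_\theta(y)\exp(i\eps e^{i\varphi}X_a)w}^2
\le\la w,G_\theta(y_\eps)w\ra.$$
Equality holds at $\eps=0$. For $w\in\Q$ we have $Gw\in\Q$ by Lemma
\ref{lem-reg}, so we may differentiate using \eqref{eq-taylor}. Since
$\delta_XG(w)=2\im X(Gw,w)$, this gives
$$E_a(w)\ge2\re\big[ie^{i\varphi}X_a(Gw,w)\big]
=-\sin\varphi\,\{X_a,G\}(w)-\cos\varphi\ \delta_{X_a}G(w).$$
For the other endpoint, use $\exp(-i\eps e^{-2\pi iz}X_b)$ and
$y_\eps=\alpha^{X_b}_{-\eps}y$. The result is
$E_b\ge-\sin\varphi\,\{X_b,G\}+\cos\varphi\ \delta_{X_b}G$.
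\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The curve $\tau\mapsto T_\tau y$ is smooth in norm and consists of smooth
elements of $\Y$. Lemmas \ref{lem-G} and \ref{lem-reg} therefore give all the
required regularity. It remains to prove the inequality.

Fix $\varphi=2\pi\theta$, write $g_z=g_z(T_\tau y)$, $g=g_\theta$ and $G=g^*g$,
and take $E_a,E_b,A_a,A_b$ at $T_\tau y$. Put $R=r\sin\varphi$. Then
$$\frac{dt}{d\varphi}=R,\quad\frac{d\log R}{d\varphi}=\cot\varphi,\quad
\frac{d\tau}{d\varphi}=-\frac1{\sin\varphi},\quad
U(m_t)^*PU(m_t)=\frac PR,$$
and $H(s)=X_b-X_a$. After conjugation by $U(m_t)^*$ and multiplication by $R$,
the inequality to be proved is $N\le\{P,G\}$, where
$$N=\frac{\partial_\theta G}{2\pi}-\frac{E_a+E_b}{\sin\varphi}
+\cot\varphi\,(\delta_{X_b}G-\delta_{X_a}G)
=\frac{\partial_\theta G}{2\pi}+A_a+A_b.$$

Let $V=\partial_zg_z|_{z=0}\in\M$. The cocycle $g_{is}$ has norm derivative
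$iV$ at $0$. So $V$ is self-adjoint and $\omega^V$ is the state with density
$D^{1/2}T_\tau(y)D^{1/2}$. In particular $\omega^V(1)=1$. Differentiating
$g_{\theta+is}=g_{is}\sigma_s(g_\theta)$ at $s=0$, with
$\sigma_s=\alpha^K_{-s}$, gives
$$i\la gw,(\partial_\theta g)w\ra=iV(gw)-\delta_Kg(gw,w).$$
Its imaginary part is
$$\tfrac12\partial_\theta G(w)+\Lambda^K_g(w)=V(gw).$$

Define $h_a$ and $h_b$ by
$$h_a(gw)=\tfrac12A_a(w)+\Lambda_g^{X_a}(w),\qquad
h_b(gw)=\tfrac12A_b(w)+\Lambda_g^{X_b}(w).$$
They are localized in $I$, because $g^{-1}\in\B\cap\M$. By Lemma \ref{lem-end}
and \eqref{eq-Lambda}, $h_a\le X_a$ and $h_b\le X_b$. Now
$P=X_a+X_b+K/2\pi$, so Proposition \ref{prop-glue}(2) with $\ell=2$ gives
$$\tfrac12N(w)+\Lambda^P_g(w)=\Big(h_a+h_b+\frac V{2\pi}\Big)(gw)\le P(gw).$$
By \eqref{eq-Lambda}, this is $N\le\{P,G\}$.
\end{proof}

\subsection{Several discs}

\begin{prop}\label{prop-adm}
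\begin{enumerate}
\item If $G(t)$ is admissible, so is $G(c-t)^{-1}$ for every $c\in\R$.
\item A product of admissible families is admissible, provided that at each
time their intervals have disjoint closures.
\item If $G$ is admissible on $(t_1,t_2)$ and norm continuous on $[t_1,t_2]$,
then
\begin{equation}\label{eq-mono}
e^{-(t_2-t_1)P}G(t_2)e^{-(t_2-t_1)P}\le G(t_1).
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
A product of two increments is $O(|\eps|^{3/2})$ in norm, so the usual rules of
differentiation apply.

(1) The derivative at $w$ is
$\dot G(G^{-1}w)\le\{P,G\}(G^{-1}w)=\{P,G^{-1}\}(w)$.

(2) Let $G=\prod_jG_j$, $g_j=G_j^{1/2}$ and $g=\prod_jg_j$. Define $h_j$ by
$h_j(g_jw)=\frac12\dot G_j(w)+\Lambda^P_{g_j}(w)$. These forms are localized in
disjoint neighborhoods of the $\overline{I_j(t)}$, and admissibility says that
$h_j\le P$. With $w_j$ as in \eqref{eq-leibniz}, locality gives
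$\dot G(w)=\sum_j\dot G_j(w_j)$. Hence, by Proposition \ref{prop-glue}(1),
$$\tfrac12\dot G(w)+\Lambda^P_g(w)=\sum_jh_j(gw)\le P(gw).$$
This is $\dot G\le\{P,G\}$.

(3) For $w\in\operatorname{Dom}L_0$ and $\eps>0$ we have
$$\la w,(G(t+\eps)-G(t))w\ra\le\int_t^{t+\eps}2\re\la G(u)w,Pw\ra\,du.$$
This extends to $\operatorname{Dom}P$, since $\operatorname{Dom}L_0$ is a core
for $P$. Let $w(t)=e^{-(t-t_1)P}w$ with $w\in\operatorname{Dom}P$. Applying the
inequality to $w(t)$ shows that the continuous function
$\la w(t),G(t)w(t)\ra$ has nonpositive upper right derivative. So it is
nonincreasing.
\end{proof}

We extend the family \eqref{eq-family} by $G(t)=1$ below the disc. By the
bounds of Lemma \ref{lem-G}, it stays norm continuous. The last assertion of
that lemma shows that \eqref{eq-mono}, for products of such families and of
their reflected inverses, passes from smooth $y$ to all $y\in\Y$.

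\section{Approximation and proof of the inequalities}\label{sec-approx}

The notation $\Y$, $g_\theta$, $G_\theta$ is carried to any interval by
covariance. For $y_\pm\in\Y$, with densities $\rho_\pm$, and a contraction $k$
in the same algebra, consider
\begin{equation}\label{eq-factor}
x=g_\theta(y_+)^*\,k\,g_\theta(y_-),\qquad\text{that is,}\qquad
D^\theta xD^\theta=\rho_+^\theta k\rho_-^\theta.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-BL}, sufficiency]
Apply to each $x_j$ a M\"obius map close to the identity that sends
$\overline{I_j}$ into $I_j$. The norms, taken on the new intervals, do not
change, and the operators converge strongly as the maps tend to the identity.
So we may assume that the closures are disjoint and that \eqref{eq-cond} is
strict. We may also assume that all the intervals are bounded.

In the lower half-plane, let $\beta_j$ be the signed hyperbolic distance to the
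geodesic of $I_j$, negative on the side of $I_j$. The region
$$C_j=\{\beta_j<\log\tan(\pi/2p_j)\}$$
is the circular cap with chord $I_j$ and interior angles $\pi/p_j$. Since
$\beta_i+\beta_j\ge d(I_i,I_j)$ everywhere, the caps have disjoint closures.

Let $\theta_j=1/2p_j$ and $y_j\in\Y$. Let $G_j(t)$, $t\le0$, be the family
\eqref{eq-family} for the disc that determines $C_j$, with
$\varphi_0=\pi/p_j$. The product $G(t)$ of these families is $1$ for very
negative $t$, and $G(0)=\prod_jG_{\theta_j}(y_j)$. Apply \eqref{eq-mono} on
each of the time intervals delimited by the heights of the lowest points of the
caps and by $0$. As $P\Om=0$, we obtain
$$\Big\Vert\prod_jg_{\theta_j}(y_j)\,\Om\Big\Vert^2=\omega(G(0))\le1.$$
Locality and the Cauchy-Schwarz inequality now give
$|\omega(x_1\cdots x_n)|\le1$ whenever each $x_j$ has the form
\eqref{eq-factor} with $\theta=\theta_j$.

For $\theta=1/2p$, the elements $\rho_+^\theta k\rho_-^\theta$ are dense in the
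unit ball of $L^p$. Indeed, every $\xi\in L^p$ can be written as
$|\xi^*|^{1/2}u|\xi|^{1/2}$ with $u$ a partial isometry. The densities arising
from $\Y$ are dense among normal states, and $\rho\mapsto\rho^\theta$ is
continuous from $L^1_+$ to $L^{2p}$ \cite{Ra}. By \eqref{eq-dual},
$\omega(x_1\cdots x_n)$ is continuous in $x_j$ for $\norm\cdot_{p_j,I_j}$ when
the other operators are fixed. We can therefore pass to the full unit balls one
variable at a time.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-hyper}, sufficiency]
Take $I_1=(-e^{-t},e^{-t})$ and $I_2=(-1,1)'$, with exponents $p$ and $r'$.
Then $d(I_1,I_2)=t$ and $\tan(\pi/2r')=\cot(\pi/2r)$. Also
$\norm{T_tx}_{p,I_1}=\norm x_{p,(-1,1)}$. Now use \eqref{eq-BL} and
\eqref{eq-dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-discs}]
By Gaussian regularization we may assume that each $x=x_j$ is entire for the
modular group of $I_j$, and that $\norm x_{2,I_j}<1$. Put
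$$\xi=D^{1/4}xD^{1/4}=\sigma_{-i/4}(x)D^{1/2}=D^{1/2}\sigma_{i/4}(x),\qquad
c=1-\norm\xi^2.$$
The densities $\rho_-=\xi^*\xi+cD$ and $\rho_+=\xi\xi^*+cD$ come from elements
$y_\pm\in\Y$. Since $|\xi|\le\rho_-^{1/2}$ and $|\xi^*|\le\rho_+^{1/2}$, the
operator $x$ has the form \eqref{eq-factor} with $\theta=\frac14$.

Let $G_j^\pm$ be the families \eqref{eq-family} for the $j$th disc, with
$y=y_\pm$ and $\varphi_0=\pi/2$. Put
$$G_j(t)=G_j^-(t)\quad(t<t_j),\qquad
G_j(t)=G_j^+(2t_j-t)^{-1}\quad(t>t_j).$$
This equals $1$ when the line misses the disc. By \eqref{eq-factor},
\begin{equation}\label{eq-jump}
x_j^*G_j(t_j+)x_j=g_{1/4}(y_-)^*k^*k\,g_{1/4}(y_-)\le G_j(t_j-).
\end{equation}

Let $G=\prod_jG_j$. Let $w(t)$ start at $\Om$ below all the discs, evolve under
the semigroup $e^{-tP}$, and be multiplied by $x_j$ at time $t_j$. Call a time
exceptional if it is the height of a lowest point, a center, a highest point or
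a point of tangency. Between exceptional times the chords have disjoint
closures, so $\la w(t),G(t)w(t)\ra$ is nonincreasing by Proposition
\ref{prop-adm}. It can jump only at the $t_j$. There it does not increase, by
\eqref{eq-jump} and locality. Hence $\norm{w(t)}\le1$ above all the discs, and
$\la\Om,w(t)\ra$ is the quantity to be estimated.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-ent}]
Put $d_j=d(I_j,I')$. Let $V_j=V_j^*\in\A(I_j)$ be entire for the modular group
of $I_j$, with $\omega^{V_j}(1)=1$. Then $\omega^{V_j}$ comes from some
$y_j\in\Y$, and $G_\theta(y_j)=1+2\theta V_j+O(\theta^2)$.

For small $\eps>0$, give $I'$ the exponent $p_0=1/(1-\eps)$, and define $p_j$
by $\tan(\pi/2p_j)=e^{d_j}\tan(\pi\eps/2)$. Then \eqref{eq-cond} holds, and
$1/p_j=\eps e^{d_j}+O(\eps^3)$. A state $\psi\le C\omega$ on $\A(I)$ has the
form $\omega(x_0\,\cdot)$ with $x_0\in\A(I')_+$. The sandwiched R\'enyi
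divergence tends to the relative entropy as its order decreases to 1
\cite{Je}, which means that $\norm{x_0}_{p_0,I'}=1+\eps S_\psi(I)+o(\eps)$.
Apply \eqref{eq-BL} with $x_j=G_{1/2p_j}(y_j)$. The terms of order $\eps$ give
$$\psi(W)\le S_\psi(I),\qquad W=\sum_je^{d_j}V_j.$$

To remove the domination, let $W_m\to W$ be Gaussian regularizations for the
modular group of $I$. The states $\psi_m=\omega^{W_m}/\omega^{W_m}(1)$ are
dominated and converge in norm. By \eqref{eq-gibbs},
$\log\omega^{W_m}(1)\le\psi_m(W_m-W)\to0$. Thus $\omega^W(1)\le1$, and
$\psi(W)\le S_\psi(I)$ for every normal state. Finally, take the supremum over
the $V_j$ in \eqref{eq-gibbs}, where entire elements suffice by regularization.
\end{proof}

\section{An estimate in one irreducible representation}\label{sec-converse}

The converse uses only that $U$ contains a representation of some lowest weight
$h\ge1$.

\begin{prop}\label{prop-conv}
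If $1<p\le r<\infty$ and $T_t$ is bounded from $L^p$ to $L^r$, then
$e^{-t}\tan(\pi/2p)\le\tan(\pi/2r)$.
\end{prop}
\begin{proof}
The conjectured optimal times add up along $p\le p_1\le r$. If $p>2$, we first
apply the contraction $L^2\to L^p$ of Section \ref{sec-approx} at its critical
time. If $r<2$, we compose with the contraction $L^r\to L^2$. So we may assume
$p\le2\le r$.

Put $\mu=\frac1{2p}-\frac14$ and $\nu=\frac14-\frac1{2r}$. For $I=(-1,1)$,
$x\in\A(I)$ and $\xi=\Delta^{1/4}x\Om$, H\"older's inequality gives
$$\norm x_{p,I}\le\norm{\Delta^{-\mu}\xi},\qquad
\norm{\Delta^\nu\xi}\le\norm x_{r,I}.$$
By \eqref{eq-SW}, $\norm{\Delta^\nu e^{-tL_0}\xi}\le C\norm{\Delta^{-\mu}\xi}$.
These vectors $\xi$ form a core for $\Delta^{-\mu}$. Hence
$B=\Delta^\nu e^{-tL_0}\Delta^\mu$ is defined on $\operatorname{Dom}\Delta^\mu$
and extends to a bounded operator.

Use the coordinate $w=(z-i)/(z+i)$ on the upper half-plane. The representation
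of lowest weight $h$ has a holomorphic family of coherent vectors $\eta(w)$,
$|w|<1$, with
$$U(\gamma)\eta(w)=\gamma'(w)^h\eta(\gamma w),\qquad
\norm{\eta(w)}=(1-|w|^2)^{-h}.$$
The first formula continues analytically to imaginary times of a one-parameter
group, as long as the orbit of $w$ stays in the disc. Write $w=\tan(u/2)$ with
$|u|<\pi/2$. Then $\Delta^\mu$ acts by $u\mapsto u+2\pi\mu$, and $e^{-tL_0}$
acts by $w\mapsto e^{-t}w$. For $u$ near $-2\pi\mu$, all three steps stay in
the disc, so
\begin{equation}\label{eq-coh}
B\,\eta\big(\tan\tfrac u2\big)=c(u)\,\eta\big(\tan\tfrac{m(u)}2\big),\quad
m(u)=2\arctan\big(e^{-t}\tan\tfrac{u+2\pi\mu}2\big)+2\pi\nu.
\end{equation}
Here $c$ is the $h$th power of the derivative of a M\"obius map of $w$, so it
does not vanish.

Suppose that the increasing function $m$ reaches $\pi/2$ at some $u_0<\pi/2$.
By analyticity, \eqref{eq-coh} holds on $[-2\pi\mu,u_0)$. As $u\to u_0$, its
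left-hand side stays bounded and its right-hand side does not. This
contradiction shows that $m(\pi/2)\le\pi/2$. Since
$\frac\pi2+2\pi\mu=\frac\pi p$ and $\frac\pi2-2\pi\nu=\frac\pi r$, this is the
claimed inequality.
\end{proof}

Theorem \ref{thm-hyper} is now proved. To finish Theorem \ref{thm-BL}, suppose
that \eqref{eq-BL} holds with some constant while \eqref{eq-cond} fails for a
pair $i,j$. Take $x_k=1$ for the other indices. By Theorem \ref{thm-hyper} with
$p=r$, the inequality persists when $I_i$ is replaced by a slightly smaller
interval. So we may assume that $d=d(I_i,I_j)>0$. A M\"obius map brings the
pair to $I_i=(-e^{-d},e^{-d})$ and $I_j=(-1,1)'$. By \eqref{eq-dual}, $T_d$ is
bounded from $L^{p_i}$ to $L^{p_j'}$. But
$e^{-d}\tan(\pi/2p_i)>\tan(\pi/2p_j')$, which forces $p_i<p_j'$ and contradicts
Proposition \ref{prop-conv}.

\begin{thebibliography}{99}
\bibitem{BCCT} J. Bennett, A. Carbery, M. Christ and T. Tao, \emph{The
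Brascamp-Lieb inequalities: finiteness, structure and extremals}, Geom. Funct.
Anal. 17 (2008).
\bibitem{Bi} P. Biane, \emph{Free hypercontractivity}, Comm. Math. Phys. 184
(1997).
\bibitem{BDL} D. Buchholz, C. D'Antoni and R. Longo, \emph{Nuclearity and
thermal states in conformal field theory}, Comm. Math. Phys. 270 (2007);
arXiv:math-ph/0603083.
\bibitem{CL} E. Carlen and E. Lieb, \emph{Optimal hypercontractivity for Fermi
fields and related non-commutative integration inequalities}, Comm. Math. Phys.
155 (1993).
\bibitem{CLL} E. Carlen, E. Lieb and M. Loss, \emph{A sharp analog of Young's
inequality on $S^N$ and related entropy inequalities}, J. Geom. Anal. 14
(2004).
\bibitem{CF} F. Ceyhan and T. Faulkner, \emph{Recovering the QNEC from the
ANEC}, Comm. Math. Phys. 377 (2020); arXiv:1812.04683.
\bibitem{GF} F. Gabbiani and J. Fr\"ohlich, \emph{Operator algebras and
conformal field theory}, Comm. Math. Phys. 155 (1993).
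\bibitem{Gr} L. Gross, \emph{Logarithmic Sobolev inequalities}, Amer. J. Math.
97 (1975).
\bibitem{GL} D. Guido and R. Longo, \emph{The conformal spin and statistics
theorem}, Comm. Math. Phys. 181 (1996).
\bibitem{HT} A. Henriques and J. Tener, \emph{A genus zero functorial CFT
associated to the vacuum sector of a conformal net}, arXiv:2608.24437.
\bibitem{Je} A. Jen\v cov\'a, \emph{R\'enyi relative entropies and
noncommutative $L_p$-spaces}, Ann. Henri Poincar\'e 19 (2018).
\bibitem{LR} H. H. Lee and \'E. Ricard, \emph{Hypercontractivity on the
$q$-Araki-Woods algebras}, Comm. Math. Phys. 305 (2011).
\bibitem{LWW} Z. Liu, J. Wan and J. Wu, \emph{Entropy contraction and
hypercontractivity for Gaussian quantum Markov semigroups}, arXiv:2610.06201.
\bibitem{Lo} R. Longo, \emph{A Bekenstein-type bound in QFT}, Comm. Math. Phys.
406 (2025).
\bibitem{Ne} E. Nelson, \emph{The free Markoff field}, J. Funct. Anal. 12
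(1973).
\bibitem{OP} M. Ohya and D. Petz, \emph{Quantum entropy and its use}, Springer,
1993.
\bibitem{PX} G. Pisier and Q. Xu, \emph{Non-commutative $L^p$-spaces}, Handbook
of the geometry of Banach spaces, Vol. 2, North-Holland, 2003.
\bibitem{Ra} Y. Raynaud, \emph{On ultrapowers of non commutative $L_p$ spaces},
J. Operator Theory 48 (2002).
\bibitem{SL} \emph{Strong locality and sharp insertion radii for unitary vertex
operator algebras}, preprint, arXiv:2612.34460.
\bibitem{Ta} M. Takesaki, \emph{Theory of operator algebras II}, Springer,
2003.
\bibitem{Wa} A. Wall, \emph{Lower bound on the energy density in classical and
quantum field theories}, Phys. Rev. Lett. 118 (2017).
\bibitem{Wu} J. Wu, \emph{Sharp logarithmic Sobolev inequalities for
$q$-Araki-Woods Ornstein-Uhlenbeck semigroups}, arXiv:2610.33686.
\end{thebibliography}

\end{document}
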